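# Burgess's bound for arbitrary boxes in finite fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a nontrivial multiplicative character of $\mathbb F_q$, $q=p^n$, has power-saving cancellation on every box of volume at least $q^{1/4+\varepsilon}$, outside at most one dilate of a subfield on which the character is trivial. This holds for every fixed $n$, every basis and all side lengths. It was previously known only for $n\le3$. We deduce it from a Burgess theorem for arbitrary weights with many almost-periods. The proof uses no estimate for multiplicative energy.

## 1. Introduction

Throughout, $\mathbb F=\mathbb F_q$ with $q=p^n$, and $\chi$ is a nontrivial multiplicative character of $\mathbb F$, with $\chi(0)=0$. We fix $0<\varepsilon\le 1/12$. **Implied constants depend only on $\varepsilon$.** Logarithms are natural, and $[T]=\{1,\dots,T\}$.

Given a basis $\omega_1,\dots,\omega_n$ of $\mathbb F$ over $\mathbb F_p$, a *box* is a set
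$$B=\Big\{\sum_{i=1}^n x_i\omega_i:\ N_i<x_i\le N_i+H_i\Big\},\qquad 1\le H_1\le\dots\le H_n\le p,$$
where $x_i,N_i,H_i$ are integers.

For $n=1$, Burgess [Bu] proved cancellation in $\sum_{x\in B}\chi(x)$ when $|B|\ge q^{1/4+\varepsilon}$. The problem of extending this to all $n$, uniformly in the basis, goes back to Davenport and Lewis. The known sufficient conditions are as follows, up to a subfield obstruction described below.

| Source | Degree | Condition |
|---|---|---|
| Davenport–Lewis [DL] | all $n$ | $H_1=\dots=H_n\ge p^{n/(2n+2)+\varepsilon}$ |
| Chang [C1] | all $n$ | $H_1\cdots H_n\ge q^{2/5+\varepsilon}$ |
| Konyagin [Ko], after Chang [C2] for $n=2$ | all $n$ | $H_1\ge p^{1/4+\varepsilon}$ |
| Gabdullin [Ga] | $n=2,3$ | $H_1\cdots H_n\ge q^{1/4+\varepsilon}$ |
| Chattopadhyay [Ct] (2026) | $n\ge3$ | $H_1^{n-2}H_{n-1}H_n\ge q^{1/4+\varepsilon}$ |

Chattopadhyay also remarks that his method gives the volume exponent $1/3$. The volume exponent $1/4$ has remained open for every $n\ge4$. We establish it for all $n$.

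Call $E\subset\mathbb F$ *exceptional* if $E$ is empty, or if $E=\lambda K$, where $\lambda\ne0$ and $K$ is a subfield with $[\mathbb F:K]\in\{2,3\}$ such that $\chi$ is trivial on $K^*$. The character is constant on $E\setminus\{0\}$, so no cancellation is possible there.

**Theorem 1.** *For every box $B$ with $|B|\ge q^{1/4+\varepsilon}$ there is an exceptional set $E$ such that*
$$\Big|\sum_{x\in B\setminus E}\chi(x)\Big|\ll n^{\varepsilon/4}p^{-\varepsilon^2/17}|B|.$$

Note that $E$ is empty whenever $\gcd(n,6)=1$.

Our starting point is an idea of Schoen and Shkredov [SS]. They observed that Burgess's method needs no progression structure, only a large set $Y$ such that all elements of $[T]\cdot Y$ are admissible shifts. They used this for sets of small doubling in $\mathbb F_p$ and reached the exponent $1/3$. We show that this structure alone gives the exponent $1/4$, and does so in extension fields too.

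**Theorem 2.** *Let $f:\mathbb F\to\mathbb C$ satisfy $\|f\|_1=\sum_x|f(x)|\le1$. Let $T\le\min(p,q^\varepsilon)$ be a positive integer, and let $Y\subset\mathbb F$ satisfy $|Y|\ge q^{1/4+\varepsilon}$. Suppose that*
$$\|f(\cdot+ty)-f\|_1\le\eta\qquad(t\in[T],\ y\in Y).$$
*Then there is an exceptional set $E$ such that*
$$\Big|\sum_{x\notin E}f(x)\chi(x)\Big|\ll \eta^{1/3}+\Big(\frac{\log q}{T}\Big)^{\varepsilon/2}.$$

The method has further consequences.

**Theorem 3.** *In each statement, $E$ is a suitable exceptional set.*

**(a)** *If $P\subset\mathbb F$ is a proper generalized arithmetic progression of rank $d$ and $|P|\ge q^{1/4+\varepsilon}$, then*
$$\Big|\sum_{x\in P\setminus E}\chi(x)\Big|\ll\big(q^{-\varepsilon/(4d)}\log q\big)^{\varepsilon/4}|P|.$$

**(b)** *If $U\subset\mathbb F$ is an affine $\mathbb F_p$-subspace of dimension at least $(1/4+\varepsilon)n$, then*
$$\Big|\sum_{x\in U\setminus E}\chi(x)\Big|\ll\Big(\Big(\frac{n\log p}{p}\Big)^{\varepsilon/2}+q^{-\varepsilon^2/3}\Big)|U|.$$

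**(c)** *If $q=p$, $s\le p^\varepsilon$, and $A_1,\dots,A_s\subset\mathbb F_p$ are arbitrary sets of size at least $p^{1/4+\varepsilon}$, then*
$$\Big|\sum_{a_1\in A_1,\dots,a_s\in A_s}\chi(a_1+\dots+a_s)\Big|\ll\Big(\frac{\log^3p}{s}\Big)^{\varepsilon/12}|A_1|\cdots|A_s|.$$

**(d)** *Let $p\ge\log^2q$. If $A,B\subset\mathbb F$ are sets with $|A|=|B|=N\ge q^{1/4+\varepsilon}$ and $|A+B|\le N\exp((\log q)^{1/2-\varepsilon})$, then*
$$\Big|\sum_{a\in A,\,b\in B}\chi(a+b)\Big|\le\#\{(a,b)\in A\times B:a+b\in E\}+O\big(N^2(\log q)^{-\varepsilon/5}\big).$$

These compare with earlier work as follows.

- Part (a) is nontrivial up to rank $c\varepsilon\log q/\log\log q$. In $\mathbb F_p$, Alsetri and Shao [AS] obtained the exponent $1/4$ for rank 2 and left higher rank open. The exponent $1/3$ for fixed rank is in [Vo, SS].
- Part (b) is nontrivial for $n=o(p/\log p)$. Summing along $\mathbb F_p$-lines [Ka, Re] requires $n\ll\sqrt p$. See also [C3].
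- Part (c) reaches Burgess's exponent for polylogarithmically many sets with no structure. For three sets, Hanson [Ha] obtained cancellation near the threshold $p^{1/2}$.
- For sets of equal size, [SS] requires $q=p$, size $p^{1/3+\varepsilon}$ and doubling at most $\exp(c\log^{1/5}p)$. That theorem saves more than (d) and does not require $A+B$ to be small.

In prime fields, the recent Szemerédi–Trotter theorem of Lewko [Le] and Miao–Xie [MX] controls multiplicative energy, and so offers another route to the exponent $1/4$. It does not give Theorem 1 in this way, because its bound contains the term $|\mathcal P||\mathcal L|/p$, where $p$ is the characteristic and not the size of the field.

**The method.** Burgess's argument needs a random ratio to avoid a bad set of size about $q^{1/2}$. The usual proofs ensure this by bounding a multiplicative energy. We instead use the ratio $(x+S)/S'$, where $S,S'$ are independent $k$-step random walks with steps $D,D'\in Y-Y$.

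For each $z$, the probability that $x+S=zS'$ is at most $8k^{-1/2}\,\mathbb P(D=zD')$ plus an equilibrium term. The first contribution sums over $z$ to $O(k^{-1/2})$, because a nonzero pair $(D,D')$ has only one ratio. The equilibrium term involves only linear subspaces, and we treat it by linear algebra.

We use the theorems of Kneser and Plünnecke–Ruzsa and Ruzsa's triangle inequality as in [TV].

## 2. Three lemmas

The first lemma is Weil's bound; see [Wa, Theorem 2.1].

**Lemma 4.** *Let $K$ be a finite field, let $Q\in K[X]$ be nonconstant, and let $\psi$ be a nontrivial character of $(K[X]/Q)^*$, extended by zero. Then*
$$\Big|\sum_{s\in K}\psi(X+s)\Big|\le(\deg Q-1)\sqrt{|K|}.$$

The second uses the level-set method of Halász [Hz], in a comparison form like that of [KKS].

**Lemma 5.** *Let $\mu$ be a probability measure on a finite abelian group $V$ that gives mass at most $1/2$ to every coset of every proper subgroup. Let $U$ be the difference of two independent samples from $\mu$, and let $U_1,\dots,U_k$ be independent copies of $U$. Then for every $v\in V$,*
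$$\mathbb P(U_1+\dots+U_k=v)\le\frac1{|V|}+\frac8{\sqrt k}\,\mathbb P(U=0).$$

*Proof.* Write the dual group $\widehat V$ additively, and put
$$\varphi(\xi)=\mathbb E\,\xi(U)=|\widehat\mu(\xi)|^2,\qquad \sigma=\sum_{\xi\ne0}\varphi(\xi),\qquad \Gamma(u)=\{\xi:1-\varphi(\xi)\le u\}.$$
We have $\sigma\le|V|\,\mathbb P(U=0)$. By Fourier inversion it therefore suffices to prove that $\sum_{\xi\ne0}\varphi(\xi)^k\le8\sigma/\sqrt k$. We may assume $k\ge2$.

Since $2(1-\varphi(\xi))=\mathbb E|1-\xi(U)|^2$, the function $\sqrt{1-\varphi}$ is subadditive. Hence the $m$-fold sumset $m\Gamma(u)$ lies in $\Gamma(m^2u)$. The average of $\varphi$ over a nontrivial subgroup $H$ is $\mathbb P(U\in H^\perp)\le1/2$. So $\Gamma(1/4)$ contains no nontrivial subgroup.

Let $0<u\le1/4$ and $m=\lfloor1/(2\sqrt u)\rfloor\ge1/(4\sqrt u)$. The set $m\Gamma(u)\subset\Gamma(1/4)$ contains $0$. It thus contains its own stabilizer, which must be trivial. Kneser's theorem gives
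$$m(|\Gamma(u)|-1)\le|m\Gamma(u)|-1\le|\Gamma(1/4)|-1\le\tfrac43\sigma.$$
Consequently
$$\sigma(u):=\sum_{\xi\in\Gamma(u)\setminus\{0\}}\varphi(\xi)\le6\sqrt u\,\sigma.$$
This also holds trivially for $u>1/4$. Finally,
$$\sum_{\xi\ne0}\varphi(\xi)^k\le\sum_{\xi\ne0}\varphi(\xi)e^{-(k-1)(1-\varphi(\xi))}=\int_0^\infty(k-1)e^{-(k-1)u}\sigma(u)\,du\le\frac{3\sqrt\pi\,\sigma}{\sqrt{k-1}}\le\frac{8\sigma}{\sqrt k}.\qquad\square$$

For a nonzero $\mathbb F_p$-subspace $W\subset\mathbb F$ and $z\in\mathbb F$, define
$$V_z=W+zW,\qquad K_z=\{\lambda\in\mathbb F:\lambda V_z\subset V_z\}.$$
The set $K_z$ is a subring of $\mathbb F$, hence a subfield. Call $z$ *regular* if $|V_z|\ge|W|^2/|K_z|$. The next proof uses the maximal-rank argument of Flanders [Fl].

**Lemma 6.** *Suppose $p>n+1$. Let $x\in\mathbb F$, and let $w,w'$ be independent and uniform in $W$. Then*
$$\mathbb P\big(w'\ne0\text{ and }(x+w)/w'\text{ is not regular}\big)\le n/p.$$

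*Proof.* Consider the $\mathbb F_p$-linear maps
$$\mathcal M_{w,w'}:W^2\to\mathbb F,\qquad (u,v)\mapsto(x+w)v-w'u.$$
Their matrix entries are affine-linear in $(w,w')$. Let $R\le n$ be their maximal rank. Some $R\times R$ minor is a nonzero polynomial of degree at most $n$. By the Schwartz–Zippel lemma, the rank is $R$ except with probability at most $n/p$.

Fix $(w,w')$ with rank $R$ and $w'\ne0$. It suffices to show that $z=(x+w)/w'$ is regular. The image of $\mathcal M_{w,w'}$ is $w'V_z$, and its kernel consists of the pairs $(zv,v)\in W^2$.

Take such a pair, and any $a,b\in W$. For $s\in\mathbb F_p$ put $\mathcal M_s=\mathcal M_{w+sa,\,w'+sb}$. Then
$$\mathcal M_s(zv,v)=s\,v(a-zb).$$

We claim that $v(a-zb)\in w'V_z$. Suppose not, and choose $e_1,\dots,e_R\in W^2$ whose images under $\mathcal M_0$ are independent. The vectors
$$\mathcal M_se_1,\ \dots,\ \mathcal M_se_R,\ v(a-zb)$$
are then independent at $s=0$. A minor witnessing this is a polynomial in $s$ of degree at most $R<p-1$, so they are also independent at some $s\ne0$. For this $s$ they all lie in the image of $\mathcal M_s$, contradicting the maximality of $R$.

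As $a,b$ were arbitrary, $vV_z\subset w'V_z$, that is, $v\in w'K_z$. So the kernel has at most $|K_z|$ elements, and $|V_z|\ge|W|^2/|K_z|$. $\square$

## 3. The random shift

**Proposition 7.** *Let $|Y|\ge q^{1/4+\varepsilon}$, and let $T\le\min(p,q^\varepsilon)$ be a positive integer. There is an exceptional set $E$ such that, for each $k\ge1$, some random element $h\in\mathbb F$ has the following properties.*

1. *$h$ is always a sum of $4k$ elements of $\pm[T]\cdot Y$.*
2. *$E+h=E$ always.*
3. *For every $x\notin E$,*
$$|\mathbb E\,\chi(x+h)|\ll k^{-1/2}+\Big(\frac{\log q}{T}\Big)^{\varepsilon/2}.$$

*Proof.* Put $L=T/\log q$ and $\theta=L^{-\varepsilon/2}$. We may assume that $L$ is large in terms of $\varepsilon$, since otherwise $E=\emptyset$ and $h=0$ will do. As $p\ge T=Ln\log p$, the prime $p$ is also large, and $p>n+1$. Since $L\le q^\varepsilon$ and $\varepsilon\le1/12$,
$$\frac np\le\frac1L\le\theta^3,\qquad \frac1T\le\theta^3,\qquad q^{-\varepsilon/8}\le\theta^3.\tag{1}$$

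Call a subfield $K$ *large* if $|K|>q^{\varepsilon/4}$. A large subfield has index less than $4/\varepsilon$, so there are $O(1)$ of them.

**Step 1: the bad set.** Define
$$\Phi(z)=\Big|\frac1T\sum_{t\in[T]}\chi(z+t)\Big|,\qquad Z=\{z\in\mathbb F:\Phi(z)>\theta\}.$$
We first show, by the moment method of Davenport and Erdős [DE], that
$$|Z|\le q^{1/2+\varepsilon}\log q.\tag{2}$$

Let $r=\lceil\log q/(2\log L)\rceil$. Then $\sqrt q\le L^r\le q$ and $3r\le\log q$. Expand $\sum_z\Phi(z)^{2r}$ over tuples in $[T]^{2r}$.

If some value occurs exactly once in a tuple, the corresponding sum over $z$ is at most $2r\sqrt q$ in modulus. This is Lemma 4 over $\mathbb F$, with $Q=\prod(X-t)$ taken over the distinct entries $t$. The remaining tuples have at most $r$ distinct entries, so there are at most $\binom Tr r^{2r}\le(3rT)^r$ of them. Thus
$$\sum_z\Phi(z)^{2r}\le2r\sqrt q+q(3r/T)^r\le2r\sqrt q+qL^{-r}\le\sqrt q\log q.$$
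Since $\theta^{-2r}=L^{\varepsilon r}\le q^\varepsilon$, this proves (2).

Next, suppose that $K$ is a large subfield and that $\chi$ is nontrivial on $K(z)^*$. We claim that
$$|Z\cap(z+K)|\ll\theta|K|.\tag{3}$$

Let $m=[K(z):K]<4/\varepsilon<p$. For distinct $t,t'\in[T]$, the traces of $z+t$ and $z+t'$ from $K(z)$ to $K$ differ by $m(t-t')\ne0$. So their minimal polynomials over $K$ are distinct. By the Chinese remainder theorem,
$$g\mapsto\chi(g(z+t))\,\overline\chi(g(z+t'))$$
is a nontrivial character modulo the product of these polynomials. Lemma 4 and (1) give
$$\sum_{s\in K}\Phi(z+s)^2\le\frac{|K|}T+2m\sqrt{|K|}\ll\theta^3|K|,$$
and (3) follows.

**Step 2: the subspace $W$ and the set $E$.** Choose a coset $y_0+W$ of an $\mathbb F_p$-subspace so as to maximize $2^{-\dim W}|Y\cap(y_0+W)|$. Put $A=(Y-y_0)\cap W$. By maximality,
$$\text{every coset of a proper subspace of }W\text{ contains at most half of }A.\tag{4}$$

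Comparison with the whole space gives $|A|\ge2^{-n}|Y|$. As $p$ is large, $2^n\le q^{\varepsilon/8}$. Hence $|W|\ge|A|\ge q^{1/4+7\varepsilon/8}$, and (2) yields
$$\frac{q^{\varepsilon/4}|Z|}{|W|^2}\le\frac{q^{\varepsilon/4}|Z|}{|A|^2}\le q^{-\varepsilon/2}\log q\ll\theta.\tag{5}$$

Let $E$ be the union of all sets $\lambda K\supset W$ for which $K$ is a subfield with $\chi$ trivial on $K^*$. Fix $w_0\in W\setminus\{0\}$. Each such set equals $w_0K$. Since $q^{1/4}<|K|<q$, the index of $K$ is 2 or 3. The two indices cannot both occur, for then $|W|\le q^{1/6}$. So $E$ is exceptional, and $E+W=E$.

From now on, fix $x\notin E$.

**Step 3: the equilibrium term.** For $w,w'$ independent and uniform in $W$, put
$$\rho_W(z)=\mathbb P(x+w=zw')=\frac{\mathbf 1[x\in V_z]}{|V_z|}.$$
Separating the case $w'=0$, we have for every $Z'\subset Z$
$$\sum_{z\in Z'}\rho_W(z)\le\mathbb P\Big(w'\ne0,\ \frac{x+w}{w'}\in Z'\Big)+\frac{|Z|}{|W|^2}.\tag{6}$$
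The same inequality holds for any subspace in place of $W$. We claim that
$$\sum_{z\in Z}\rho_W(z)\ll\theta.\tag{7}$$

The nonregular $z\in Z$ contribute $O(\theta)$, by (6), Lemma 6, (1) and (5). A regular $z$ for which $K_z$ is not large has $\rho_W(z)\le q^{\varepsilon/4}/|W|^2$. By (5), these also contribute $O(\theta)$.

It remains to treat, for each large subfield $K$, the $z\in Z$ with $K_z=K$. Let $\widetilde W$ be the $K$-span of $W$. For these $z$ the space $V_z$ is a $K$-space. Hence $V_z=\widetilde W+z\widetilde W$ and $\rho_W(z)=\rho_{\widetilde W}(z)$. By (6) for $\widetilde W$, and (5), it suffices to prove that
$$|Z\cap\Pi|\ll\theta|\Pi|\qquad\text{whenever }\Pi=(x+\widetilde W)/\lambda,\quad\lambda\in\widetilde W\setminus\{0\}.$$

The set $\Pi$ is an affine $K$-subspace. It is a union of cosets $z+K$, because $1\in\widetilde W/\lambda$. By (3), the cosets for which $\chi$ is nontrivial on $K(z)^*$ contain $O(\theta|\Pi|)$ points of $Z$ in total.

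Every other coset lies in one of the $O(1)$ subfields $K'\supset K$ on whose nonzero elements $\chi$ is trivial. If $\Pi\subset K'$, then $W\subset\lambda K'$ and $x\in\lambda K'$, contradicting $x\notin E$. So $\Pi\cap K'$ is empty or a proper affine $K$-subspace of $\Pi$. It therefore has at most $|\Pi|/|K|\le\theta|\Pi|$ elements. This proves (7).

**Step 4: the walk.** Let $D$ be the difference of two independent uniform elements of $A$, and let $S$ be a sum of $k$ independent copies of $D$. Let $D',S'$ be independent copies of $D,S$, and let $\tau$ be independent and uniform in $[T]$. Define
$$h=S+\tau S'.$$
Properties 1 and 2 hold because $A-A\subset(Y-Y)\cap W$.

If $S'\ne0$, the average of $\chi(x+h)$ over $\tau$ has modulus $\Phi((x+S)/S')$. Also $\mathbb P(S'=0)\le1/|A|\le\theta$. Therefore
$$|\mathbb E\,\chi(x+h)|\le2\theta+\sum_{z\in Z}\mathbb P(S-zS'=-x).\tag{8}$$

Fix $z$, and let $\mu$ be the law of $a-za'$ on $V_z$, where $a,a'$ are independent and uniform in $A$. If $V'$ is a proper subgroup of $V_z$, then at least one of $W\cap V'$ and $\{w\in W:zw\in V'\}$ is a proper subspace of $W$. Condition on $a'$ in the first case and on $a$ in the second. By (4), every coset of $V'$ has $\mu$-mass at most $1/2$.

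The difference of two independent samples from $\mu$ has the law of $D-zD'$. Since $S-zS'$ always lies in $V_z$, Lemma 5 gives
$$\mathbb P(S-zS'=-x)\le\rho_W(z)+8k^{-1/2}\,\mathbb P(D=zD').\tag{9}$$
A pair $(D,D')\ne(0,0)$ satisfies $D=zD'$ for at most one $z$. Hence, by (5),
$$\sum_{z\in Z}\mathbb P(D=zD')\le1+\frac{|Z|}{|A|^2}\ll1.\tag{10}$$
Property 3 follows from (7)–(10). $\square$

**Proof of Theorem 2.** We may assume $\eta\le1$. Take $E$ and $h$ from Proposition 7. By property 1, $\|f(\cdot-h)-f\|_1\le4k\eta$. By property 2,
$$\sum_{x\notin E}f(x-h)\chi(x)=\sum_{x\notin E}f(x)\chi(x+h).$$
Taking expectations and using property 3, we obtain
$$\Big|\sum_{x\notin E}f(x)\chi(x)\Big|\ll k\eta+k^{-1/2}+\Big(\frac{\log q}T\Big)^{\varepsilon/2}.$$
Choose $k=\lceil\eta^{-2/3}\rceil$, or let $k\to\infty$ if $\eta=0$. $\square$

## 4. Progressions, boxes, subspaces and iterated sums

**Proof of Theorem 3(a).** Write $P=\{a_0+\sum_{i\le d}x_ia_i:x_i\in[H_i]\}$, where all the sums are distinct. Put $R=q^{\varepsilon/(4d)}$. We may assume $R\ge2\log q$, as the claim is otherwise trivial. Then $R\ge2$, so $d\le\log q$.

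Set $T=\lfloor R\rfloor\ge R/2$. Since $p^d\ge|P|>q^{1/4}$, we have $T\le\min(p,q^{\varepsilon/2})$. Let
$$Y=\Big\{\sum_{i\le d}y_ia_i:\ y_i\in\mathbb Z,\ 0\le y_i<H_i/T^2\Big\}.$$
Each $y_i$ takes $\lceil H_i/T^2\rceil$ values. So $P$ is covered by $T^{2d}\le q^{\varepsilon/2}$ translates of $Y$, and $|Y|\ge q^{1/4+\varepsilon/2}$.

For $f=\mathbf 1_P/|P|$, $t\in[T]$ and $y=\sum y_ia_i\in Y$,
$$\|f(\cdot+ty)-f\|_1\le2\sum_{i\le d}\frac{ty_i}{H_i}\le\frac{2d}T\le\frac{2\log q}T.$$
Theorem 2, with $\varepsilon/2$ in place of $\varepsilon$, bounds the normalized sum by $O((R^{-1}\log q)^{\varepsilon/4})$. $\square$

**Proof of Theorem 1.** A box is a proper progression of rank $n$, where sides of length one are allowed. Part (a) gives the factor
$$\big(p^{-\varepsilon/4}\,n\log p\big)^{\varepsilon/4}\ll n^{\varepsilon/4}p^{-\varepsilon^2/17}.\qquad\square$$

**Proof of Theorem 3(b).** Apply Theorem 2 with $f=\mathbf 1_U/|U|$, $Y=U-U$, $\eta=0$ and $T=\min(p,\lfloor q^\varepsilon\rfloor)$. $\square$

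**Proof of Theorem 3(c).** We may assume that $p$ is large and that $\Lambda=s/\log^3p\ge1$. We find almost-periods by a standard entropy argument; compare [Ra, §4].

Let $X_i$ be independent and uniform in $A_i$, and let $f_j$ be the law of $X_1+\dots+X_j$, with $f_0$ the point mass at $0$. The entropies $H(f_j)$ lie in $[0,\log p]$. So for some $j\in[s]$,
$$\mathbb E_{a\in A_j}D_{\rm KL}\big(f_{j-1}(\cdot-a)\,\|\,f_j\big)=H(f_j)-H(f_{j-1})\le\frac{\log p}s.$$
By the inequalities of Markov and Pinsker, there is $A'\subset A_j$ with $|A'|\ge|A_j|/2$ such that
$$\|f_{j-1}(\cdot-a)-f_j\|_1\le2\sqrt{(\log p)/s}\qquad(a\in A').$$

Fix $a_0\in A'$ and put $Y=A'-a_0$, so that $|Y|\ge p^{1/4+\varepsilon/2}$. Convolution with a probability measure does not increase the $\ell^1$ norm. Hence
$$\|f_s(\cdot+ty)-f_s\|_1\le4t\sqrt{(\log p)/s}\qquad(y\in Y,\ t\ge1).$$
Apply Theorem 2 to $f_s$ with $\varepsilon/2$, $T=\lfloor s^{1/3}\rfloor$ and $\eta=4\Lambda^{-1/6}$. The resulting bound is $\ll\Lambda^{-1/18}+\Lambda^{-\varepsilon/12}\ll\Lambda^{-\varepsilon/12}$. $\square$

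## 5. Sets with small sumset

Here $Y$ comes from the construction of Schoen and Shkredov [SS], which builds on [CRS]. We apply it to the almost-periods given by the Croot–Sisask lemma [CS], in the following form; see [Sa, §4].

**Lemma 8.** *Let $A,B\subset\mathbb F$ be nonempty with $|A+B|\le M|B|$. Let $m\ge2$ and $0<\gamma\le1$. For $g:\mathbb F\to\mathbb C$ put $G(u)=\mathbb E_{b\in B}\,g(u+b)$. Then there is $X\subset A$ with $|X|\ge(2M)^{-O(m/\gamma^2)}|A|$ such that*
$$\|G(\cdot+u)-G\|_m\le\gamma\|g\|_m\qquad(u\in X-X).$$
*The norms are taken with respect to counting measure.*

**Proof of Theorem 3(d).** We may assume that $q$ is large, so $p$ is odd. Put
$$M=\exp((\log q)^{1/2-\varepsilon}),\qquad\delta=(\log q)^{-\varepsilon/5},\qquad k=\lceil\delta^{-2}\rceil,\qquad T=\lfloor\log^2q\rfloor.$$
Let $l\ll\log\log q$ be the least integer with $2^l>T$, and let $J=4kl$. Write $JA$ for the $J$-fold sumset and $\lambda\cdot A$ for a dilate.

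By the Plünnecke–Ruzsa and Ruzsa triangle inequalities, the set $\Omega=A+B+JA-JA$ has size at most $M^{O(J)}N$. Apply Lemma 8 with
$$g=\chi\mathbf 1_\Omega,\qquad m=\lceil J\log M\rceil,\qquad\gamma=\delta/J.$$
Then $\|g\|_m\ll N^{1/m}$, and the resulting set $X$ satisfies $\log(N/|X|)\ll J^3\delta^{-2}\log^2M$. For $h\in J(X-X)$, Hölder's inequality gives
$$\big|\mathbb E_{a,b}\,\chi(a+b+h)-\mathbb E_{a,b}\,\chi(a+b)\big|=\big|\mathbb E_{a}\big(G(a+h)-G(a)\big)\big|\le N^{-1/m}J\gamma\|g\|_m\ll\delta.\tag{11}$$

We have $|A-2\cdot A|\le|A-A-A|\le M^3N$. As in [Bk], Ruzsa's triangle inequality gives
$$N\,|A-2^j\cdot A|\le|A-2\cdot A|\,|2\cdot A-2^j\cdot A|.$$
By induction, $|A-2^j\cdot A|\le M^{3j}N$ for all $j\ge1$. Therefore the map
$$X^l\to\prod_{j=1}^{l-1}(A-2^j\cdot A),\qquad(x_0,\dots,x_{l-1})\mapsto(x_j-2^jx_0)_{1\le j<l},$$
has a fibre of size at least $N(|X|/N)^lM^{-3l^2}$.

Points of this fibre are determined by $x_0$. Fix one point $x^*$ in it, and let $Y$ be the set of differences $x_0-x_0^*$ as $x$ ranges over the fibre. Then
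$$\log(N/|Y|)\ll l^4\delta^{-8}\log^2M=l^4(\log q)^{1-2\varepsilon/5}=o(\log q),$$
so $|Y|\ge q^{1/4+\varepsilon/2}$.

Moreover, $2^j(x_0-x_0^*)=x_j-x_j^*\in X-X$ for $0\le j<l$. Binary expansion gives $[T]\cdot Y\subset l(X-X)$.

Apply Proposition 7 to $Y$, with $\varepsilon/2$ in place of $\varepsilon$. The random shift $h$ lies in $J(X-X)$, so (11) holds for it. Whenever $a+b\notin E$,
$$|\mathbb E_h\,\chi(a+b+h)|\ll k^{-1/2}+(\log q)^{-\varepsilon/4}\ll\delta.$$
Average (11) over $h$, and bound the terms with $a+b\in E$ trivially. $\square$
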